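\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Long-range order in the unitary Fermi gas]{Long-range order in the unitary Fermi gas with many spin states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider fermions in three dimensions with $2n$ spin states and $Sp(2n)$-invariant point interactions. We prove that for large but fixed $n$ the gas has off-diagonal long-range order in the thermodynamic limit. This holds for any given scattering length, including the unitary limit, and any given temperature below the critical temperature of BCS theory. Moreover, the pair correlation function converges to the square of the BCS gap as $n\to\infty$, uniformly in the distance, the volume and the ultraviolet cutoff. The case $n=1$ at unitarity remains open.
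\end{abstract}

\maketitle

\section{Introduction}

Point interactions describe a gas in which the range of the forces is much shorter than all other lengths, so that the scattering length $a$ is their only parameter. For cold fermionic atoms $1/a$ can be tuned through zero. The gas is then observed to remain superfluid along the whole crossover from Cooper pairs to bound molecules \cite{Zw}. The strongly interacting case $1/a=0$ is known as the unitary Fermi gas.

Given $n\geq1$ pairs of spin states $(\nu,\up),(\nu,\dn)$, all of mass $1/2$, the formal Hamiltonian is
\begin{equation}\label{formal}
\sum_{\nu,\sigma}\int|\nabla c_{\nu\sigma}(x)|^2\,dx-\frac Un\int\Big|\sum_{\nu=1}^nc_{\nu\dn}(x)c_{\nu\up}(x)\Big|^2dx\,,
\end{equation}
where $|X|^2=X^*X$ and $U$ has to be renormalized. For $n=1$ this is the $N+M$ system of \cite{DFT,FT} with equal masses. General $n$ was introduced in \cite{NS,VSR}, in order to study the unitary gas by a formal expansion in $1/n$.

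Rigorous work has concentrated on stability, which fails for bosons \cite{Th}. Stability holds, in suitable ranges of masses, for the $N+1$ system \cite{CDFMT,MS1} and, by a result of Moser and Seiringer \cite{MS2}, for the $2+2$ system. Recently Goto \cite{Go} proved it for all particle numbers in the case of equal masses, together with the existence of the thermodynamic limit of the energy.

The next question is whether the pairs condense, in the sense of off-diagonal long-range order \cite{Ya}. This is well understood within the BCS approximation \cite{Le,HHSS}. For the many-body system it amounts to the breaking of a continuous symmetry. The method of infrared bounds \cite{DLS} needs spatial reflection positivity, which is not available here. The recent preprint \cite{OA} on condensation in the thermodynamic limit concerns dilute bosons. An asymptotic formula for the free energy would not suffice either, since slow variations of the phase destroy the order at an arbitrarily small cost per volume.

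In this paper we prove long-range order for \eqref{formal} when $n$ is large enough. The number $n$ stays fixed while the volume tends to infinity and the range of the interaction tends to zero. No smallness of the density or of the scattering length is assumed. We are not aware of an earlier published proof of long-range order for a Fermi gas with point interactions. Our threshold for $n$ is not explicit, and the method does not reach the experimentally relevant unitary gas with $n=1$.

\section{The model}

We use the usual lattice regularization \cite{WC}. Let $\eps<1<L$ be powers of $2$ and $\Lambda=(\eps\Z/L\Z)^3$. We write $\int dx$ for $\eps^3\sum_{x\in\Lambda}$ and normalize the fermion operators by $\{c_{\nu\sigma}(x),c_{\nu\sigma}(y)^*\}=\eps^{-3}\delta_{xy}$. Let $-\nabla^2$ be the nearest-neighbor Laplacian, with symbol $e_\eps(k)$, and let $d\Gamma$ denote second quantization. For $\mu\in\R$ the Hamiltonian on Fock space is
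\begin{equation}
H=d\Gamma(-\nabla^2-\mu)-\frac Un\int|P(x)|^2dx\,,\qquad P=\sum_{\nu=1}^nP_\nu\,,\quad P_\nu=c_{\nu\dn}c_{\nu\up}\,,
\end{equation}
where
\begin{equation}
\frac1U=\int_{[-\pi/\eps,\pi/\eps]^3}\frac1{2e_\eps(k)}\frac{dk}{(2\pi)^3}-\frac1{8\pi a}\,,\qquad \frac1a\in\R\,.
\end{equation}
Point interactions correspond to $\eps\to0$. For $n=1$ this limit yields the quadratic form used in \cite{FT,MS2}, see \cite[Prop.~3.1]{Go}. All our bounds will be uniform in $\eps$.

We denote by $\langle\,\cdot\,\rangle$ the Gibbs state of $H$ at temperature $T=1/\beta$, defined as a limit if $T=0$. The pair field is
\begin{equation}
\Phi(x)=\frac Un P(x)\,.
\end{equation}

\section{Main result}

With $E_k=\sqrt{(k^2-\mu)^2+\Delta^2}$, let
\begin{equation}
\mathcal B_T(\Delta)=\int_{\R^3}\Big[k^2-\mu-E_k+\frac{\Delta^2}{2k^2}-2T\ln\big(1+e^{-E_k/T}\big)\Big]\frac{dk}{(2\pi)^3}-\frac{\Delta^2}{8\pi a}\,.
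\end{equation}
This function is strictly convex in $\Delta^2$. Its unique minimizer $\Delta_T\geq0$ is the BCS gap, and it depends continuously on $T$.

\begin{theorem}\label{thm}
Let $\mu,1/a\in\R$ and $T_0,\delta>0$. There are $n_0$, $L_0$ and $\eps_0>0$ such that
\begin{equation}
\sup_{x,y\in\Lambda}\big|\langle\Phi(x)^*\Phi(y)\rangle-\Delta_T^2\big|\leq\delta
\end{equation}
for all $n\geq n_0$, $L\geq L_0$, $\eps\leq\eps_0$ and $0\leq T\leq T_0$.
\end{theorem}

Since $n_0$ does not depend on $L$ or $\eps$, this gives condensation in the sense of Yang.

\begin{corollary}
If $\Delta_T>0$, there are $c,n_0,L_0,\eps_0>0$ such that for $n\geq n_0$, $L\geq L_0$ and $\eps\leq\eps_0$ the two-particle density matrix of the Gibbs state has an eigenvalue at least $cnL^3$. The same is true for every limit point of the Gibbs states as $\eps\to0$.
\end{corollary}

\begin{proof}
Let $Y$ be the average over $x$ and $\nu$ of the operators $2b^s_\nu(x)$ of Lemma~\ref{short}(a) below. By that lemma and \eqref{super}, $Y$ approximates the average of $\Phi$ in mean square, uniformly in $n$ and $L$. Hence $\langle|Y|^2\rangle\geq\Delta_T^2/2$ for a fixed small $s$. The operator $Y$ annihilates a pair whose wave function has squared norm at most $C_s/(nL^3)$, which proves the first claim.

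Now identify lattice functions with trigonometric polynomials. The same two estimates bound $\langle d\Gamma(1+|k|^{1/2})\rangle$ by $CnL^3$, so the Gibbs states are precompact in trace norm as $\eps\to0$. The operators $Y$ are uniformly bounded and converge strongly, and the second claim follows.
\end{proof}

For $\mu>0$ and any $a$, one has $\Delta_T>0$ below a positive critical temperature. At unitarity this temperature is approximately $0.66\mu$. Above it we obtain that the correlation is small, but we do not prove that it decays.

The proof of Theorem~\ref{thm} has two parts. We first show that in all states of low free energy the pair field is locally close to a continuous classical function. We then show, by induction on the length scale, that the phase of this function cannot vary. The induction rests on a consequence of the Lee--Yang property: a slow variation of the phase can be turned into a jump at a controlled cost.

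\section{Proof of Theorem \ref{thm}}

It suffices to consider $0<T\leq T_0$. All statements below are meant for $n$ and $L$ large and $\eps$ small. The thresholds may depend on auxiliary constants, but never on the states, scales or families of cubes involved. The notation $\lesssim$ hides constants depending only on $\mu$, $a$ and $T_0$. We write $\av_B$ for the average over $B$.

Let $h=1-\nabla^2$, let $p_\tau$ be the convolution kernel of $e^{-\tau h}$, and let $w=\int_0^\infty p_\tau(0)\,d\tau$. We use the standard bound $\|e^{c|x|}p_\tau\|_1+\tau^{3/4}\|e^{c|x|}p_\tau\|_2\lesssim e^{-c\tau}$. Put
\[
b_\nu=\frac{P_\nu}w\,,\qquad b=\frac1n\sum_\nu b_\nu\,,\qquad H_\nu=d\Gamma_\nu(h)-2w\int|b_\nu|^2 .
\]
With $N=\sum_\nu N_\nu$ the number operator and $\alpha=2w-Uw^2$, we have
\begin{equation}\label{decomp}
H=\sum_\nu H_\nu+2w\sum_\nu\int|b_\nu-b|^2+\alpha n\int|b|^2-(\mu+1)N\,.
\end{equation}
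As $\eps\to0$ and $L\to\infty$, we have $w\to\infty$, $Uw\to2$ and $\alpha\to(1-1/a)/(2\pi)$. Note that $\Phi=Uw\,b$.

States $\omega$ are assumed to commute with the fermion parity. With $S(\omega)$ the entropy, let
\[
\cF(\omega)=\frac{\omega(H)-TS(\omega)}n\,,\qquad K(\omega)=\cF(\omega)-\min\cF\,,\qquad \cE=\frac1n\sum_\nu(H_\nu+N_\nu)\,.
\]

\subsection{Bounds at short distances}

In this subsection we fix $\nu$ and omit it from $c$ and $b$. For real $f$ we write $f_x=f(\cdot-x)$ and $c_\sigma(f)=\int fc_\sigma$. Let $\psi_\sigma(x,\tau)=c_\sigma((p_\tau)_x)$ and
\[
Q_\up=-\partial_\tau\psi_\up-\psi_\dn^*\,b(x)\,,\qquad Q_\dn=-\partial_\tau\psi_\dn+\psi_\up^*\,b(x)\,,\qquad R_\sigma=\psi_\sigma\,b(x)\,.
\]
The anticommutation relations give
\begin{equation}\label{square}
\sum_\sigma\big(|Q_\sigma|^2+|R_\sigma|^2\big)=\sum_\sigma|\partial_\tau\psi_\sigma|^2+2\re b^*\partial_\tau(\psi_\dn\psi_\up)+2p_{2\tau}(0)|b|^2 ,
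\end{equation}
and therefore
\begin{equation}\label{sos}
H_\nu=2\int_0^\infty d\tau\int dx\sum_\sigma\big(|Q_\sigma|^2+|R_\sigma|^2\big)\,.
\end{equation}
In particular $H_\nu\geq0$, as was shown by a different method in \cite{Go}. For a particle $i$, let $d_i$ be the minimum of $1$ and its distance to the nearest other particle in the same spin state.

\begin{lemma}\label{short}
There is an $s_0>0$ such that the following holds.

{\rm(a)} For $\eps/s_0\leq s\leq s_0$ there are real $f,g$ supported in the unit ball, with $\|f\|_2,\|g\|_2\lesssim1$, $\|hf\|_2,\|hg\|_2\lesssim s^{-2}$ and $\|g\|_1\lesssim s^{3/2}$, such that $b^s_\nu(x)=s^{-2}c_\dn(f_x)c_\up(g_x)$ satisfies $\int|b_\nu-b_\nu^s|^2\lesssim s(H_\nu+N_\nu)$.

{\rm(b)} For $X\in\{b_\nu,c_\up,c_\dn\}$ and $|y|\leq1$ we have $\int|X(x+y)-X(x)|^2dx\lesssim|y|(H_\nu+N_\nu)$. Moreover $d\Gamma_\nu(|k|^{1/2})\lesssim H_\nu+N_\nu$.

{\rm(c)} $\sum_id_i^{-2}\lesssim H_\nu+N_\nu$.
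\end{lemma}

\begin{proof}
Fix a vector $\Psi$ and write $\|X\|^2=\int\|X(x)\Psi\|^2dx$. Let $q(\tau)^2=\sum_\sigma(\|Q_\sigma\|^2+\|R_\sigma\|^2)$ and
\[
\kappa(s)=s\,q(s^2)+s^{-1}\int_0^{s^2}q\,d\tau+s^{1/2}\int_{s^2}^\infty\tau^{-3/4}q\,d\tau\,.
\]
By \eqref{sos} and Hardy's inequality, $\int\kappa^2ds/s\lesssim\langle\Psi,H_\nu\Psi\rangle$. We write $X\approx X'$ if $\|X-X'\|\lesssim s^{5/2}\kappa(s)$. This relation is preserved under left multiplication by uniformly bounded operators. If a second point $y$ occurs, $y-x$ is kept fixed.

Choose $0\leq u\in C_c^\infty((1,4))$, $u\neq0$. Let $f$ be the $L^2$-normalization of $\int u(\tau/s^2)p_\tau\,d\tau$, and put $g=s^2hf$ and $\hat b=s^2b$. Integrating $Q_\sigma$ and $R_\sigma$ against $u(\tau/s^2)$, and $R_\sigma$ against $u'(\tau/s^2)$, we get
\begin{equation}\label{rel}
\begin{gathered}
c_\up(g_x)\approx c_\dn(f_x)^*\hat b(x)\,,\qquad c_\dn(g_x)\approx-c_\up(f_x)^*\hat b(x)\,,\\
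c_\sigma(f_x)\hat b(x)\approx c_\sigma(g_x)\hat b(x)\approx0\,.
\end{gathered}
\end{equation}
It follows that
\begin{equation}\label{bapprox}
\hat b(x)\approx c_\dn(f_x)c_\up(g_x)\approx c_\dn(g_x)c_\up(f_x)\,.
\end{equation}
With $\tilde g=g-\langle f,g\rangle f$, it also follows that $c_\dn(\tilde g_x)c_\up(g_x)\approx0$ and $c_\dn(f_y)^*c_\up(g_y)\approx0$. The commutator of these two bounded operators is
\[
-\langle\tilde g_x,f_y\rangle\,c_\up(g_x)c_\up(g_y)\approx0\,.
\]

As $s$ and $\eps/s$ tend to $0$, $\langle\tilde g_x,f_y\rangle$ converges uniformly to a smooth radial function of $(y-x)/s$. The limit vanishes at the origin, where its Laplacian equals $-\lim\|\tilde g\|_2^2<0$. Thus, if $s_0$ is small, both $\langle\tilde g_x,f_y\rangle$ and $\langle g_x,f_y\rangle$ are bounded away from zero for $(y-x)/s$ in a fixed annulus. For such $y$ we have $c_\sigma(g_x)c_\sigma(g_y)\approx0$ for both spins, and hence $c_\sigma(g_y)\hat b(x)\approx0$ by \eqref{bapprox}. Using \eqref{rel} once more,
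\[
0=\{c_\dn(g_y),c_\up(g_x)\}\approx\langle g_x,f_y\rangle\big(\hat b(x)-\hat b(y)\big)\,.
\]
By adding displacements, $\hat b(x)\approx\hat b(y)$ whenever $|x-y|\lesssim s$.

So far only the last term of $\kappa$ was used, and it is $\lesssim\langle\Psi,H_\nu\Psi\rangle^{1/2}$ for every $s$. This proves (b) for $b_\nu$. It also proves (a), since a smooth cutoff to the unit ball changes $f$ and $g$ by $O(e^{-c/s})$. In particular
\begin{equation}\label{contact}
\int|b_\nu|^2\lesssim sH_\nu+s^{-1}N_\nu\,.
\end{equation}

Next, with $v=s^{-1/2}\int_0^{s^2}p_\tau\,d\tau$, which satisfies $\|v\|_2\lesssim1$, we have
\begin{equation}\label{cdec}
c_\up(x)=\psi_\up(x,s^2)+s^{1/2}c_\dn(v_x)^*b(x)+\int_0^{s^2}Q_\up\,d\tau\,.
\end{equation}
Hence the number of particles with momentum $|k|\geq1/s$ is $\lesssim s(H_\nu+N_\nu)$ for all $s\leq1$. This implies the rest of (b).

For (c), let $\varphi=s^{3/2}p_{s^2}$ and $|x-y|\leq s$, and let $e,e'\in\{g,\varphi\}$. We have $c_\up(e_x)\hat b(y)\approx c_\up(e_x)\hat b(x)\approx0$. We claim that $c_\up(e_x)c_\up(e'_y)\approx0$. If one of the two functions is $g$, this follows from \eqref{rel}. Otherwise we integrate over $\tau\geq s^2$ the bound
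\[
\big\|\partial_\tau\big(\psi_\up(x,\tau)\psi_\up(y,\tau)\big)\big\|\lesssim\tau^{-3/4}q(\tau)+\tau^{-3/2}\|b(x)-b(y)\|\,,
\]
which follows from the definitions of $Q_\up$ and $R_\up$. By \eqref{cdec} we conclude that $s^{3/2}c_\up(y)c_\up(e_x)\approx0$.

Let $\chi_x\leq\int_{|y-x|\leq s}|c_\up(y)|^2dy$ be the projection onto configurations with an $\up$ particle within distance $s$ of $x$. Then $\chi_xc_\up(e_x)\approx0$. Since $\chi_x$ commutes with the $\dn$ operators, \eqref{bapprox} and \eqref{cdec} give $s^{3/2}\chi_xc_\up(x)\approx0$. In other words, the expected number of $\up$ particles with $d_i\leq s$ is $\lesssim s^2\kappa(s)^2$. The same holds for $\dn$. Integrating against $s^{-3}ds$ and using $d_i\geq\eps$ proves (c).
\end{proof}

\subsection{Bound on the local energy}

Suppose that in the state $\omega$ all particles lie in a union $G$ of unit cubes. For every $\delta>0$ we then have $N_\nu\leq\delta\sum d_i^{-2}+C_\delta|G|$ by packing, and
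\[
TS(\omega)\leq\delta\,\omega\big(d\Gamma(|k|^{1/2})\big)+C_\delta n|G|
\]
by the Gibbs variational principle and Jensen's inequality. Together with \eqref{decomp}, \eqref{contact} and Lemma~\ref{short}, this gives
\begin{equation}\label{super}
\cF(\omega)\geq c\,\omega(\cE)+\frac{2w}n\sum_\nu\int\omega(|b_\nu-b|^2)-C|G|\,.
\end{equation}
Since $\min\cF\leq0$, we get $\langle\cE\rangle\lesssim L^3$. We need a local version, with no error proportional to the total volume.

\begin{lemma}\label{local}
Let $O(x)\geq0$ be even operators, localized within distance $1$ of $x$, with $\int O\lesssim\cE$. For every state $\omega$ and every $0\leq\chi\leq1$ that is constant on dyadic unit cubes,
\[
\int\chi\,\omega(O)\lesssim\int\chi+K(\omega)\,.
\]
\end{lemma}

\begin{proof}
We may assume that $\chi$ is the indicator function of a set $G$. We separate the particles near $G$ from the others by marking them at random.

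\emph{The marking.} Let $\theta$ be a Lipschitz function equal to $\pi/2$ within distance $10$ of $G$ and to $0$ beyond distance $11$. Let $\gamma(x)=(1-\operatorname{dist}(x,\Sigma))_+$, where $\Sigma=\{8\leq\operatorname{dist}(\cdot,G)\leq13\}$. In a configuration $X$, give each pair $i,k$ with the same $\nu$, opposite spins and distance $r_{ik}$ an independent exponential clock of rate
\[
\lambda_{ik}=r_{ik}^{-4}\min\{\gamma(x_i),\gamma(x_k),(1-r_{ik})_+\}^4 ,
\]
with $0/0=0$. If a clock rings before time $1$ and both particles are still unmatched, they are matched. Each particle is then marked independently with probability $\sin^2\theta(x_i)$, except that a matched $\dn$ particle copies the mark of its partner.

Let $p(Z|X)$ be the law of the marked set $Z$. Define an isometry into two copies of Fock space by
\[
\mathcal U|X\rangle=\sum_Z\sqrt{p(Z|X)}\,|Z\rangle|X\setminus Z\rangle\,,
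\]
keeping the order of the creation operators. A pair with $r_{ik}=0$ is either matched at time $0$, or has no clocks and deterministic marks. In both cases it gets a common mark and has no influence on the other particles. Hence the operators $P$ of the two copies satisfy $P^{(1)}\mathcal U=\sin\theta\,\mathcal UP$ and $P^{(2)}\mathcal U=\cos\theta\,\mathcal UP$, and $\mathcal U$ preserves the interaction energy exactly.

If $X'$ arises from $X$ by a jump of particle $i$ to a neighboring site, the corresponding matrix element of the kinetic energy is multiplied by $1-\mathcal H$, where
\[
\mathcal H=1-\sum_Z\sqrt{p(Z|X)p(Z|X')}
\]
is the squared Hellinger distance. It vanishes unless $x_i$ is within distance $2$ of $\Sigma$.

\emph{The localization error.} Consider only particles with the same $\nu$ as $i$ and within distance $2$ of it. Let $j$ be a nearest one of opposite spin, if there is one, and put $r=r_{ij}$ and $\Gamma=\Gamma_i=1+\sum_{k\neq i,j}r_{ik}^{-4}$. We claim that
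\begin{equation}\label{hell}
\mathcal H\lesssim\eps^2\Gamma^{1/2}.
\end{equation}
We may assume that $\eps^4\Gamma$ is small. Since $\sqrt{\mathcal H}$ is a metric that decreases under measurable maps, we can change the parameters one group at a time. The change of $\theta(x_i)$ contributes $O(\eps^2)$.

For $k\neq j$, the quantity $\lambda_{ik}^{1/4}$ changes by at most $C\eps(1+\lambda_{ik}^{1/4})/r_{ik}$. With $\bar\lambda$ the geometric mean of the old and the new rate, this implies
\[
\Big(\sqrt{\lambda_{ik}}-\sqrt{\lambda'_{ik}}\Big)^2\lesssim\eps^2\big(\Gamma^{1/2}\bar\lambda_{ik}+\Gamma^{-1/2}r_{ik}^{-4}\big)\,.
\]
The matching is a jump process. The formula for its path density shows that the squared Hellinger distance between the two processes is
\[
1-\bar{\mathbb E}\exp\Big(-\frac12\int_0^1\sum\Big(\sqrt{\lambda_{ik}}-\sqrt{\lambda'_{ik}}\Big)^2dt\Big)\,,
\]
where the sum runs over the currently unmatched pairs and $\bar{\mathbb E}$ refers to the rates $\bar\lambda$. Particle $i$ is matched at most once, so $\bar{\mathbb E}\int\sum\bar\lambda_{ik}\,dt\leq1$. This gives \eqref{hell} for these rates. If $r^4\Gamma\geq1/16$, the same argument covers $k=j$.

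If $r^4\Gamma<1/16$, we treat the clock of $\{i,j\}$ by conditioning on all others. Let $\tau$ be the first time at which another clock involving $i$ or $j$ rings. Its rate is $\lesssim(\gamma(x_i)+r+\eps)^4\Gamma$. The smaller of the two rates of $\{i,j\}$, call it $\lambda$, satisfies
\[
1+\lambda\gtrsim(\gamma(x_i)+r+\eps)^4(r+\eps)^{-4}.
\]
All ringing times of $\{i,j\}$ before $\tau'=\min\{\tau,1\}$ give the same matching, and so do all times after $1$. Comparing the two exponential laws with these identifications bounds the conditional $\mathcal H$ by $C\eps^2(r+\eps)^{-2}e^{-\lambda\tau'/2}$. If $\tau>1$ and $x_i\notin\Sigma$, the marks do not depend on this clock at all. Averaging over $\tau$ thus yields $\mathcal H\lesssim\eps^2(r+\eps)^2\Gamma$, which completes the proof of \eqref{hell}.

We have $\Gamma_i^{1/2}\lesssim1+\sum_ss^{-2}m_s(i)^{1/2}$, where $s\leq2$ is dyadic and $m_s(i)$ counts the $k\neq i,j$ with $r_{ik}\leq s$. Suppose that $m_s(i)\geq1$ for some $i$ in a cube of side $s$. Then the concentric cube of side $3s$ contains $m\geq2$ particles with $d_k\leq6s$, and at most two others. These satisfy $\sum d_k^3\lesssim s^3$, so $m^{3/2}\lesssim\sum(s/d_k)^{3/2}$ by Jensen's inequality. Summing over cubes and $s$, we bound $\sum_i\Gamma_i^{1/2}$ by $C\sum_kd_k^{-2}$, where $k$ stays within distance $7$ of the particles $i$. If necessary we move the distances $8,\dots,13$ above outwards by a constant, so that all these $k$ lie outside $G$.

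\emph{Iteration.} Let $G_m$ be the set of points within distance $50m$ of $G$, and let $J(G)=n^{-1}\sum_{x_k\in G}d_k^{-2}$, summed over all $\nu$. Apply the construction to $G_m$, and let $\omega_1,\omega_2$ be the states of the marked and the unmarked particles. By subadditivity of the entropy,
\[
\cF(\omega_1)+\cF(\omega_2)\leq\cF(\omega)+C\omega\big(J(G_{m+1}\setminus G_m)\big)\,.
\]
Here $\cF(\omega_2)\geq\min\cF$, and $\omega_1$ agrees with $\omega$ within distance $1$ of $G_m$. For $X_m=\omega(J(G_m)+\int_{G_m}O)$, \eqref{super} and Lemma~\ref{short}(c) therefore give
\[
X_m\lesssim K(\omega)+|G_{m+1}|+X_{m+1}-X_m\,.
\]
As in Widman's hole-filling argument \cite{Wi}, this reads $X_m\leq\vartheta(X_{m+1}+K(\omega)+|G_{m+1}|)$ with a fixed $\vartheta<1$. Since $|G_m|\lesssim(m+1)^3|G|$, iteration proves the lemma.
\end{proof}

Let $b^s=n^{-1}\sum_\nu b^s_\nu$ and $\rho=n^{-1}\sum_{\nu,\sigma}|c_{\nu\sigma}|^2$. By Lemma~\ref{short}, Lemma~\ref{local} applies to $s^{-1}|b-b^s|^2$ and to
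\begin{align*}
e(x)={}&\rho(x)+|b(x)|^2\\
&+\int_{|y|\leq1}\Big(|b(x+y)-b(x)|^2+\frac1n\sum_{\nu,\sigma}|c_{\nu\sigma}(x+y)-c_{\nu\sigma}(x)|^2\Big)\frac{dy}{|y|^{7/2}}\,.
\end{align*}

\subsection{Bound on fluctuations}

The next lemma is the only source of the condition that $n$ be large. It is a variant of the approximating Hamiltonian method \cite{Bo}.

Let $\cC$ be a family of dyadic cubes of equal side, with union $\Omega$, and let $b_B=\av_Bb$. Let $\cA$ be a self-adjoint operator on $L^2(\Omega)$ with $\|\cA\|\leq1$, let $|j|\leq1_\Omega$, and put
\[
W=\int b^*\cA b-2\re\int\bar jb\,.
\]
For $0<\lambda\leq|B|$, let $\omega$ minimize
\begin{equation}\label{nonlin}
K(\omega)+\omega(W)-\lambda\sum_{B\in\cC}|\omega(b_B)|^2 .
\end{equation}

\begin{lemma}\label{sharp}
The state $\omega$ is the Gibbs state of $H'=H+nW'$, where $W'$ is $W$ with $j$ replaced by $j'=j+\lambda\sum_B\omega(b_B)1_B/|B|$. If the cubes have side at least $r$, then
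\[
\sum_{B\in\cC}\omega\big(|b_B-\omega(b_B)|^2\big)\leq\delta\big(|\cC|+K(\omega)\big)\,,
\]
provided that $n$ and $1/\eps$ are large in terms of $\delta$, $\lambda$ and $r$.
\end{lemma}

\begin{proof}
Let $\cF'$ be the functional $\cF$ for $H'$. Minimality means that
\[
\cF'(\omega')-\cF'(\omega)\geq\lambda\sum_B|\omega'(b_B)-\omega(b_B)|^2
\]
for all $\omega'$, which proves the first claim. Write $\tilde X=X-\omega(X)$. Take for $\omega'$ the Gibbs state of $H'-t\re b_B$ or $H'-t\im b_B$ and expand to second order in $t$. This gives $(\tilde b_B,\tilde b_B)\lesssim T/(n\lambda)$ for the Duhamel two-point function \cite{DLS}. Its spectral representation, the Cauchy--Schwarz inequality and $x^2\coth^2x\leq1+x^2$ then show that for every $Y$,
\begin{equation}\label{duh}
\big|\omega(\{\tilde Y^*,\tilde b_B\})\big|^2\lesssim\frac1{n\lambda}\Big(T\|Y\|^2+\omega\big([Y^*,[H',Y]]\big)\Big)\,.
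\end{equation}

For a real kernel $A$, let $Y=n^{-1}\sum_\nu\iint A(x,y)c_{\nu\dn}(y)c_{\nu\up}(x)\,dx\,dy$ and
\[
\mathsf S(x)=\frac1n\sum_\nu\Big(c_{\nu\up}(x)^*c_{\nu\up}\big(A(\cdot,x)\big)+c_{\nu\dn}(x)^*c_{\nu\dn}\big(A(x,\cdot)\big)\Big)\,.
\]
Then $[Y,b(x)^*]=(A(x,x)-\mathsf S(x))/(nw)$ and
\begin{equation}\label{comm}
\begin{gathered}
[Y,H']=[Y,d\Gamma(h-\mu-1)]-\int\big(A(x,x)-\mathsf S(x)\big)Z(x)\,dx\,,\\
Z=2b-w^{-1}(\alpha b+\cA b-j')\,.
\end{gathered}
\end{equation}

We choose $Y=\av_Bb^s$. The norms of $Y$ and of the first term in \eqref{comm} are at most $C_s$. The kernel $A$ is supported in the unit neighborhood $B^+$ of $B$, and $|A(x,x)|\leq C_s/|B|$. Each of $\mathsf S(x)$ and $[Y^*,\mathsf S(x)]$ is an average of operators $c_{\nu\sigma}(x)^*X$ with $\|X\|\leq C_{s,r}/|B|$. The Cauchy--Schwarz inequality therefore gives
\[
\omega\big([Y^*,[H',Y]]\big)+n\big|\omega([b_B,Y^*])\big|\leq C_{s,r}\Big(1+\frac1{|B|}\int_{B^+}\omega(\rho+|Z|^2)\Big)\,.
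\]
By Lemma~\ref{local}, the sum of the right side over $B$ is at most $C_{s,r}(|\cC|+K(\omega))$. Finally,
\[
\omega(|\tilde b_B|^2)\leq2|\omega(\tilde Y^*\tilde b_B)|+\omega(|b_B-Y|^2)\,,
\]
and the last terms add up to at most $C_rs(|\cC|+K(\omega))$. We choose first $s$ and then $n$.
\end{proof}

\subsection{Bounds on small cubes}

For cubes $c,c'$, let
\[
I(c)=\av_c|b|^2\,,\qquad D(c,c')=\av_{x\in c,\,x'\in c'}|b(x)-b(x')|^2 .
\]

\begin{lemma}\label{base}
There is a constant $C_0$ such that for every $\sigma>0$ one can find a dyadic $r_0\leq\sigma$ and $0<q_0\leq\sigma r_0^3$ with the following property. Call the dyadic cubes of side $r_0$ cells. For every state $\omega$, every set $\mathcal I$ of cells and every set $\mathcal J$ of pairs of equal or adjacent cells,
\[
\sum_{\mathcal I}\omega(I(c))\leq C_0|\mathcal I|+\frac{K(\omega)}{q_0}\,,\qquad\sum_{\mathcal J}\omega(D(c,c'))\leq\sigma^2|\mathcal J|+\frac{K(\omega)}{q_0}\,.
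\]
\end{lemma}

\begin{proof}
\emph{Regularity.} Fix a small $\gamma>0$ and a number $A_0$. Consider a sequence of minimizers of \eqref{nonlin} with $j=0$, in which the range of $\cA$ and the side of the cubes are at most $1$. Suppose that $\eps$, $1/L$, $\|\cA\|$ and $\lambda/|B|$ are at most $\delta\to0$, and that
\begin{equation}\label{goodpt}
\int e^{-\gamma|x|}\omega(e(x))\,dx\leq A_0\,,\qquad\int_{|x|\leq1/\delta}\omega\big(|b-\omega(b)|^2\big)\leq\delta\,.
\end{equation}
By the compact embedding of $H^{1/4}$, along a subsequence $\omega(b)\to m$ and $\omega(\rho)^{1/2}\to u$ in $L^2_{\rm loc}(\R^3)$. The $L^{12/5}$ norms of $m$ and $u$ on unit balls grow at most like $e^{\gamma|x|}$. Also $\omega(|b|^2)^{1/2}\to|m|$.

For $f\in C_c^\infty(\R^3)$ we use \eqref{comm} with $A=2\int_0^\infty e^{-\tau h}fe^{-\tau h}d\tau$. Then $[Y,d\Gamma(h)]=2w\int fb$ and $A(x,x)=(\Pi*f)(x)$, where $\Pi=2\int p_\tau^2\,d\tau$ has integral $w$. A Fourier transform shows that
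\[
wf-\Pi*f\to\frac1{4\pi}\Big(\sqrt{1-\nabla^2/4}-1\Big)f\,.
\]
Moreover $\|A(x,\cdot)\|_2\leq(\phi*|f|)(x)$ with $\phi=2\int p_\tau\|p_\tau\|_2\,d\tau$, and in the limit $\phi(x)\lesssim|x|^{-5/2}e^{-c|x|}$. Since $\omega([Y,H'])=0$, we obtain
\begin{equation}\label{ell}
\Big|\sqrt{1-\nabla^2/4}\;m\Big|\lesssim|m|+\phi*\big(u(1+|m|)\big)\,.
\end{equation}

We now iterate. Multiplication by $u$ raises the reciprocal integrability exponent by $5/12$. Convolution with $\phi$ lowers it by almost $1/6$, and inverting the operator on the left lowers it by almost $1/3$. The net gain is almost $1/12$, and the exponential decay of the kernels controls the tails. After finitely many steps the right side of \eqref{ell} is in $L^p_{\rm loc}$ with $p>3$. Thus $m$ is H\"older continuous near $0$, with a bound depending only on $A_0$.

Consequently there is a $C_0=C_0(A_0)$, and for every $\sigma$ there are $r_0$ and $\delta$, such that the above assumptions imply
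\begin{equation}\label{concl}
\omega(I(c))\leq C_0/2\,,\qquad\omega(D(c,c'))\leq\sigma^2/2
\end{equation}
for equal or adjacent cells with $0\in c$. The origin can be replaced by any other point.

\emph{Summation.} Let $O_i$, $1\leq i\leq k$, be the operators in one of the two sums of the lemma, located at points $x_i$. Let $\omega$ minimize \eqref{nonlin} for $W=-q_0\sum O_i$, where $\cC$ consists of the cubes of a small side $r$ within distance $2/\delta$ of the $x_i$. It suffices to bound this minimum from below by $-q_0C_0k$ or $-q_0\sigma^2k$, respectively.

Let $e_i=\int e^{-\gamma|x-x_i|}\omega(e)$, so that $\omega(O_i)\leq C_{r_0}e_i$. By Lemma~\ref{local}, the sum of any $k'$ of the $e_i$ is at most $A_0k'/2+C_{r_0}K(\omega)$, where $A_0$ does not depend on $r_0$. This fixes $A_0$. The indices with $e_i>A_0$ thus contribute at most $C_{r_0}K(\omega)$ to $\sum\omega(O_i)$. We choose $q_0$ so small that $q_0C_{r_0}\leq1/2$ and $\|\cA\|\leq\delta$.

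We have $\int_B|b-b_B|^2\lesssim r^{1/2}\int_Be$. By Lemmas~\ref{local} and \ref{sharp}, the number of indices at which the second condition in \eqref{goodpt} fails is therefore an arbitrarily small multiple of $k+K(\omega)$, if $r$ is small and $n$ is large. The last term in \eqref{nonlin} is such a multiple as well, if $\lambda$ is chosen small after $r$ and before $n$. All remaining indices satisfy \eqref{concl}, and the lower bound follows.
\end{proof}

\subsection{Bounds from the Lee--Yang property}

For functions $0\leq V\leq1$ and $z:\Lambda\to\mathbb C$, let
\begin{equation}
F_V(z)=\min_\omega\Big[K(\omega)+\int V\omega(|b-z|^2)\Big]\geq0\,.
\end{equation}
This is the cost of making the pair field follow $z$ on the support of $V$. It is invariant under multiplication of $z$ by a constant phase.

\begin{lemma}\label{LY}
{\rm(a)} The function $y\mapsto F_V(\sqrt y)$, $y\geq0$, is convex and has non-positive third derivative.

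{\rm(b)} Let $|z(x)|=M$ for all $x$, and let $F_V(z)\leq M^2\int V$. Every interval of length $t\leq2$ contains a number $\tau$ such that the function $\zeta$, equal to $Me^{i}$ where $\im z>\tau M$ and to $Me^{-i}$ elsewhere, satisfies
\[
F_V(\zeta)\lesssim\frac1t\Big(F_V(z)\,M^2\int V\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We first show that
\[
\cZ(j,j')=\Tr\exp\Big(-\beta H-\beta n\int\big(V|b|^2-jb^*-j'b\big)\Big)
\]
is a locally uniform limit of polynomials $\cZ_m$ with non-negative coefficients and no zeros when all $\re j(x),\re j'(x)>0$. For the attractive Hubbard model, a Lee--Yang theorem in the pairing field was proved in \cite{RMZT}.

After a change of signs depending on the number of $\up$ particles, Fock space is a tensor square in which $P_\nu(x)=c_\nu(x)\otimes c_\nu(x)$. Consider the trace of a product of free propagators and of factors $1+j_kP_\nu(x)^*$ and $1+j'_lP_\nu(x)$, each with its own variable. By Wick's theorem and the Cauchy--Binet formula, it is a positive multiple of
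\[
\sum_{|X|=|X'|}j^Xj'^{X'}(\det G_{X,X'})^2=\prod_kj_k\prod_lj'_l\,\det\begin{pmatrix}j^{-1}&G\\-G^T&j'^{-1}\end{pmatrix}
\]
with $G$ real. The last matrix has positive definite Hermitian part, so there are no zeros. A factor $1+uP_\nu^*P_{\nu'}$ with $u\geq0$ is produced by applying $1+u\,\partial_{j_k}\partial_{j'_l}$ and setting $j_k=j'_l=0$. These operations preserve the absence of zeros, by \cite[Prop.~2.2]{LS} and Hurwitz's theorem. Since $Uw^2\geq V$, the Trotter formula proves our claim.

(a) The function $z\mapsto\cZ(Vz,Vz)$ of one variable is even, of exponential type, and has only imaginary zeros. It is therefore a multiple of $\prod_k(1+z^2/t_k^2)$ with real $t_k$. This implies (a).

(b) Let $p(u)$ be $\cZ_m(MVu,MV/u)$ times a large power of $\prod u_x$, normalized by $p(1)=1$. It is a homogeneous polynomial, of degree $d$ say, without zeros when all $u_x$ lie in a common open half-plane. It is also the generating function of a random vector $k=(k_x)$. For $|u_x|=1$,
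\begin{equation}\label{char}
-\ln|p(u)|\to\beta n\big(F_V(Mu)-F_V(M)\big)\qquad\text{as }m\to\infty\,.
\end{equation}

Write $z/M=v+iv'$. The form $p(t+sv+s'v')$ has only real zeros in $t$ for real $s,s'$. The theorem of Helton and Vinnikov \cite{HV,LPR} states that a ternary form with this property and leading term $t^d$ equals $\det(t+sA+s'A')$, with real symmetric $d\times d$ matrices $A,A'$. Comparing second-order terms gives $\Tr A^2=\mathbb E(k\cdot v^2)-\Var(k\cdot v)$, and likewise for $A'$. Hence
\[
|p(v+iv')|^2=|\det(A+iA')|^2\leq e^{\Tr(A^2+A'^2)-d}=e^{-\Var(k\cdot v)-\Var(k\cdot v')}.
\]
In the limit we obtain $F_V(M)\leq F_V(z)$ and $\Var(k\cdot v')\leq2\beta nF_V(z)$.

We have $\im(\partial_xp/p)\leq0$ when all variables are in the upper half-plane. It follows, as in \cite{BBL}, that $C_{xy}=-\operatorname{Cov}(k_x,k_y)\geq0$ for $x\neq y$. Since $\sum k_x=d$,
\[
\Var(k\cdot f)=\frac12\sum_{x\neq y}C_{xy}\big(f(x)-f(y)\big)^2 .
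\]
The polynomial $\cZ_m$ is invariant under $(j,j')\mapsto(e^{i\theta}j,e^{-i\theta}j')$. As a function of one variable, with the others positive, it therefore has only negative zeros. The corresponding exponent is a sum of independent Bernoulli variables, and its variance is at most its mean. In the limit, with $\omega$ the minimizer for $F_V(M)$, this gives
\[
\sum_{x\neq y}C_{xy}=\sum_x\Var k_x\leq4\beta nM\int V|\omega(b)|\leq8\beta nM^2\int V\,.
\]

Let $k_\tau$ be the sum of the $k_x$ with $v'(x)>\tau$. As in Cheeger's inequality \cite{Ch},
\[
\int\Var k_\tau\,d\tau=\frac12\sum_{x\neq y}C_{xy}|v'(x)-v'(y)|\lesssim\beta n\Big(F_V(z)M^2\int V\Big)^{1/2}
\]
by the Cauchy--Schwarz inequality. The generating function of $k_\tau$ has only real zeros, so $k_\tau$ is also a sum of independent Bernoulli variables. Consequently $|p(\zeta/M)|=|\mathbb Ee^{2ik_\tau}|\geq e^{-C\Var k_\tau}$. Only finitely many $\zeta$ occur, so we can pass to the limit in \eqref{char}, and (b) follows.
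\end{proof}

\subsection{Bound on the amplitude}

From now on $\sigma$ is small, $r_0$ and $q_0$ are given by Lemma~\ref{base}, and $t=\sigma^{1/16}$. Let $M^2=\langle|b(0)|^2\rangle\lesssim1$.

Let $\mathcal I$ index either disjoint pairs of distinct cells $c_i,c_i'$, with $O_i=D(c_i,c_i')$, or distinct cells $c_i=c_i'$, with $O_i=\pm I(c_i)$. Write $O(z,z')$ for $|z-z'|^2$ or $\pm|z|^2$, respectively.

\begin{lemma}\label{values}
Let $0<q\leq\sigma^2q_0$. There are a state $\omega_0$ with $K(\omega_0)\lesssim q|\mathcal I|$, a set $\mathcal I_0\subset\mathcal I$ with $|\mathcal I\setminus\mathcal I_0|\lesssim\sigma|\mathcal I|$, and numbers $|z_i|,|z_i'|\lesssim1$, such that
\[
\av_{c_i}\omega_0(|b-z_i|^2)+\av_{c'_i}\omega_0(|b-z'_i|^2)\leq\sigma\qquad\text{for }i\in\mathcal I_0\,,
\]
and such that every state $\omega$ satisfies
\[
\sum_{\mathcal I}\omega(O_i)\leq\sum_{\mathcal I_0}O(z_i,z_i')+C\sigma|\mathcal I|+\frac{K(\omega)}q\,.
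\]
\end{lemma}

\begin{proof}
Let $\omega_0$ minimize \eqref{nonlin} for the given cells, with $W=-q\sum O_i$ and $\lambda=\sigma q$. Put $z_i=\omega_0(b_{c_i})$ and $z_i'=\omega_0(b_{c_i'})$. Comparison with the Gibbs state and Lemma~\ref{base} give $K(\omega_0)\lesssim q|\mathcal I|$. By the same lemma, the values $\omega_0(I(c))$ that exceed $2C_0$ add up to $O(\sigma^2|\mathcal I|)$. By Lemmas~\ref{sharp} and \ref{base}, the left sides of the first inequality also add up to $O(\sigma^2|\mathcal I|)$. We discard the indices at which either quantity is too large. For the others $\omega_0(O_i)=O(z_i,z_i')+O(\sigma)$, and the last claim follows from the minimality of $\omega_0$.
\end{proof}

We shall combine this with the pigeonhole principle: among $\sigma|\mathcal I|$ bounded pairs of complex numbers, at least $c\sigma^3|\mathcal I|$ lie within distance $\sqrt\sigma$ of a single pair. Let $q_*=\sigma^4q_0$.

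\begin{lemma}\label{ampl}
For every set $\mathcal I$ of cells and every state $\omega$,
\[
\sum_{\mathcal I}\big|\omega(I(c))-M^2\big|\lesssim t^4|\mathcal I|+\frac{K(\omega)}{q_*}\,.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{values} with $q=q_*$ and both signs, and call the resulting numbers $z_i^\pm$. Suppose that $|z_i^+|^2-|z_i^-|^2\geq t^4$ for at least $\sigma|\mathcal I|$ indices. We select a subfamily on which $(z_i^+,z_i^-)$ is within $\sqrt\sigma$ of one pair $(z^+,z^-)$, and let $V$ be constant on each of its cells, with integral $q_0$. Then $F_V(|z^\pm|)\lesssim\sigma\int V$.

By convexity, $0\leq F_V(\sqrt y)\lesssim\sigma\int V$ for $y$ between $|z^-|^2$ and $|z^+|^2$. To the right of this interval, Lemma~\ref{LY}(a) bounds $F_V(\sqrt y)$ by its quadratic interpolant at the endpoints and the midpoint. On the other hand, Lemma~\ref{base} gives a lower bound. For a large constant $y$ we obtain
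\[
\Big(\frac y2-C_0\Big)\int V\leq F_V(\sqrt y)\lesssim\sigma t^{-8}y^2\int V\,,
\]
which is impossible for small $\sigma$.

Adding the two inequalities from Lemma~\ref{values}, we conclude that
\[
\sum_{\mathcal I}\big(\omega(I(c))-\omega'(I(c))\big)\lesssim t^4|\mathcal I|+\frac{K(\omega)+K(\omega')}{q_*}
\]
for any two states. We take one of them to be the Gibbs state and split $\mathcal I$ according to the sign of the summand.
\end{proof}

\subsection{Bound on the phase}

In this subsection $M$ is bounded away from zero, and constants may depend on its lower bound. Dividing $b$ by $M$, and $K$ and $F_V$ by $M^2$, we may assume that $M=1$.

We fix a large power of two $\ell$, put $\eta=1/(4\log_2\ell)$, and then take $\sigma$ small depending on $\ell$. Let
\[
q_1=\sigma q_*\,,\qquad q_2=\sigma^4\eta q_1\,,\qquad Q(r)=q_1(r/r_0)^{1/2}.
\]
All cubes are dyadic, of side at least $r_0$. We shall prove the following statement by induction on $R$, with a constant independent of $R$.

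\begin{lemma}\label{phase}
Let $(c_i,c_i')$, $i\in\mathcal I$, be pairs of cells, each pair lying in its own cube of side $R$. For every state $\omega$,
\begin{equation}\label{AR}
\sum_{\mathcal I}\omega(D(c_i,c_i'))\lesssim t|\mathcal I|+\frac{K(\omega)}{q_2}\,.
\end{equation}
\end{lemma}

Averaging over the cells gives the same bound for the sum of $\omega(\av_B|b-b_B|^2)$ over any family of cubes of side $R$. Lemma~\ref{ampl} and the first bound of Lemma~\ref{base} extend to larger cubes in the same way.

\begin{proof}
For $R=r_0$, Lemma~\ref{base} gives \eqref{AR} even with $q_0$ in place of $q_2$. Assume \eqref{AR} for all sides smaller than $R$. A \emph{profile} is a function of modulus one that is constant on cells.

\emph{Step 1: Construction of profiles.} Let $\cC$ be a family of cubes of side $r\leq R$, let $V\leq C_\ell q_1r_0^{-3}$ be supported in their union, and let $\zeta$ be a profile. Suppose that $F_V(\zeta)\leq E$, where $E/(Q(r)|\cC|)$ lies between two positive constants depending on $\ell$. We claim that there are a state $\omega$ and a profile $z$ with
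\begin{equation}\label{prof}
K(\omega)+\int V\omega(|b-\zeta|^2)\leq2E\,,\qquad\sum_{B\in\cC}\av_B\omega(|b-z|^2)\lesssim t|\cC|\,.
\end{equation}

Let $s\geq r_0$ be the smallest dyadic length with $Q(r)(s/r)^3\geq\sigma q_2$. Divide the given cubes into cubes of side $s$, and let $m$ be their total number. Either $s=r_0$ and $E\leq tq_*m$, or $r_0<s<r$ and $E\leq tq_2m$.

Apply Lemma~\ref{sharp} to the small cubes, with $W=\int V|b-\zeta|^2$ and $\lambda=\sigma^2q_2$. By Lemma~\ref{base}, the last term in \eqref{nonlin} is at most a small multiple of $E+K(\omega)$. This gives the first inequality. For $z$ we take the phase of $\omega(b_B)$ on each small cube $B$. The second inequality then follows from Lemmas~\ref{sharp} and \ref{ampl} and from \eqref{AR} at scale $s$.

\emph{Step 2: The cost of walls.} Given $\omega$ and $z$, call a cube $B$ \emph{good} if $\av_B\omega(|b-z|^2)\leq\sqrt t$. A \emph{wall} of size $r$ at level $\tau$ is a pair of good cubes of side $r$, equal or sharing a face, such that $\im z\geq\tau+\eta$ on at least $1/32$ of the first cube and $\im z\leq\tau$ on at least $1/32$ of the second. We claim that if there are $m$ disjoint walls of size $r\leq R$ at a common level, then
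\begin{equation}\label{wall}
K(\omega)\geq Q(r)\,m\,.
\end{equation}

Every wall $(B,B')$ has $\omega(D(B,B'))\gtrsim\eta^2$. If $r\leq\ell r_0$, we connect cells by chains of adjacent cells and use Lemma~\ref{base}. This gives $K(\omega)\geq c_\ell q_0m$, and hence \eqref{wall}.

For larger $r$ we use induction on $r$. Suppose that \eqref{wall} fails. Let $V$ be constant on each wall, with integral $\ell^{9/4}Q(r)$. Then $F_V(z)\leq2Q(r)m$. Lemma~\ref{LY}(b), applied to the interval $(\tau,\tau+\eta)$, gives a profile $\zeta$ with values $e^{\pm i}$ and
\[
F_V(\zeta)\leq E:=C\eta^{-1}\ell^{9/8}Q(r)m\,.
\]
Each of the two values is taken on at least $1/64$ of every wall.

Divide a wall into cubes of side $r/\ell$, and color each of them by a value that $\zeta$ takes on at least half of it. There are two cases.
\begin{itemize}
\item Both colors have frequency at least $1/256$. The isoperimetric inequality then yields $c\ell^2$ disjoint pairs of adjacent cubes with different colors.
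\item One color has frequency less than $1/256$. The corresponding value is then taken on a set of volume $\gtrsim r^3$ inside cubes of the other color. In these cubes, consider the maximal subcubes in which this set has density greater than $1/2$. The maximal ones among their parents are disjoint and cover the set, and its density in each of them is between $1/16$ and $1/2$.
\end{itemize}
In both cases we find disjoint pairs of equal or adjacent cubes of side at most $r/\ell$, with total volume $\gtrsim r^3/\ell$, such that $\zeta=e^i$ on at least $1/16$ of the first cube and $\zeta=e^{-i}$ on at least $1/16$ of the second.

Let $\omega'$ and $z'$ be given by Step 1. Within the walls, the set where $|z'-\zeta|>1/4$ has volume $\lesssim(\eta^{-1}\ell^{-9/8}+t)mr^3$. The selected cubes that are not good for $(\omega',z')$ have total volume $\lesssim\sqrt t\,mr^3$. Both volumes are much smaller than $mr^3/\ell$. Hence selected pairs of total volume $\gtrsim mr^3/\ell$ are walls for $(\omega',z')$ at level $-1/2$. By the induction hypothesis, however, their volume is at most
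\[
\sum_{r'\leq r/\ell}\frac{2E}{Q(r')}\,2r'^3\lesssim\eta^{-1}\ell^{9/8-5/2}\,mr^3 .
\]
This is a contradiction for large $\ell$, and \eqref{wall} is proved. Here we used that the dimension is three.

\emph{Step 3: Growth of a phase difference.} Let $\eta_0>0$ be a small absolute constant. Given a non-empty family $\mathcal I'\subset\mathcal I$, let $B_i(s)$ and $B_i'(s)$ be the cubes of side $s$ containing $c_i$ and $c_i'$. Let $V_s$ be constant on each of these cubes, with integral $\eta Q(s)$. We call $\mathcal I'$ \emph{separated at scale $s$} if $B_i(s)\neq B'_i(s)$ for all $i\in\mathcal I'$ and there is a profile $\zeta$ such that
\begin{itemize}
\item $\zeta=e^{i}$ on at least $3/4$ of each $B_i(s)$,
\item $\zeta=e^{-i}$ on at least $3/4$ of each $B_i'(s)$,
\item $F_{V_s}(\zeta)\leq\eta_0\int V_s$.
\end{itemize}
We claim that no family is separated at any scale.

Suppose that $\mathcal I'$ is separated at scale $s$. Apply Step 1 to the cubes of side $s'=\min\{\ell s,R\}$ containing its cells, with $E=\eta_0\int V_s$. For at least $3/4$ of the indices, all ancestors of $B_i(s)$ and $B_i'(s)$ up to side $s'$ are good, $\im z\geq1/2$ on half of $B_i(s)$, and $\im z\leq-1/2$ on half of $B_i'(s)$.

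If $\im z\geq\tau+\eta$ on half of a cube, and its parent is good but not a wall at level $\tau$, then $\im z>\tau$ on $31/32$ of the parent. There is an analogous statement for upper bounds. We apply these statements at most $\log_2\ell$ times, with levels that do not depend on $i$. By \eqref{wall}, the number of indices that meet a wall is at most
\[
2\log_2\ell\cdot\frac{2E}{Q(s)}=2\eta_0|\mathcal I'|\,.
\]
For at least half of the indices we therefore have $\im z>1/4$ on $31/32$ of $B_i(s')$ and $\im z<-1/4$ on $31/32$ of $B'_i(s')$. In particular these two cubes are distinct, so $s'=\ell s<R$.

For this subfamily, $F_{V_{s'}}(z)\lesssim(\ell^{-1/2}+\sqrt t)\int V_{s'}$. Lemma~\ref{LY}(b), applied to the interval $(-1/4,1/4)$, shows that the subfamily is separated at scale $\ell s$, if $\ell$ is large. This cannot be repeated indefinitely, which proves the claim.

\emph{Step 4: Conclusion.} Pairs with $c_i=c_i'$ are covered by Lemma~\ref{base}. To the others we apply Lemma~\ref{values} with $q=q_2$. It suffices to show that fewer than $t|\mathcal I|$ indices have $|z_i-z_i'|^2\geq t$.

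Suppose otherwise. By Lemma~\ref{ampl} for $\omega_0$, half of these indices have $|z_i|,|z_i'|=1+O(t^3)$. The pigeonhole principle gives a subfamily and numbers $z,z'$ of modulus one with $|z-z'|\geq\sqrt t/2$, such that the profile equal to $z$ on the $c_i$ and to $z'$ on the $c_i'$ has $F_{V_{r_0}}\lesssim t^6\int V_{r_0}$. After a rotation, $z'=\bar z$ and $\im z\geq\sqrt t/4$. Lemma~\ref{LY}(b) now shows that the subfamily is separated at scale $r_0$, contradicting Step 3. The constant in \eqref{AR} comes from Lemma~\ref{values} alone, and thus does not depend on $R$.
\end{proof}

\subsection{Combining the bounds}

Consider a sequence with $n,L\to\infty$ and $\eps\to0$, along which $T$ and $M$ converge. We claim that
\begin{equation}\label{fin1}
\sup_{x,y}\big\langle|b(x)-b(y)|^2\big\rangle\to0\,,
\end{equation}
and that there are states $\omega$ with
\begin{equation}\label{fin2}
K(\omega)\lesssim1\,,\qquad\av_\Lambda\omega(|b-M|^2)\to0\,.
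\end{equation}
If $M\to0$, the Gibbs state satisfies both. Otherwise we use Lemma~\ref{phase} with $R=L$ and a single pair of cells. By translation invariance and Lemma~\ref{short}(b), $\langle|b(x)-b(x')|^2\rangle\lesssim r_0$ within a cell. Since $\sigma$ is arbitrary, \eqref{fin1} follows.

For \eqref{fin2} we apply Lemma~\ref{sharp} to $\cC=\{\Lambda\}$, with $W=0$ and $\lambda=\sigma q_2$. Then $K(\omega)\lesssim\sigma q_2$. After a gauge rotation, Lemmas~\ref{ampl} and \ref{phase} give $\av_\Lambda\omega(|b-M|^2)\lesssim t$.

By \eqref{fin1}, $\langle\Phi(x)^*\Phi(y)\rangle-4M^2\to0$ uniformly in $x$ and $y$. We show in the next section that \eqref{fin2} implies $2M-\Delta_T\to0$. Every sequence with $n,L\to\infty$ and $\eps\to0$ has a subsequence of the kind considered, so this proves Theorem~\ref{thm}. \hfill\qed

\section{The value of $M$}

In this section $T$ and $\Delta$ denote the limits of the temperature and of $2M$. Completing the square in the interaction bounds $H$ from above by the BCS Hamiltonian with gap $\Delta_T$. Hence
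\begin{equation}\label{upper}
\limsup L^{-3}\min\cF\leq\mathcal B_T(\Delta_T)\,.
\end{equation}

For a lower bound, let $\omega$ satisfy \eqref{fin2}. Since $w\to\infty$, \eqref{super} shows that also $n^{-1}\sum_\nu\av_\Lambda\omega(|b_\nu-M|^2)\to0$. Fix $\tau>0$ and $0<\delta<1$. Keeping only times larger than $\tau$ in \eqref{sos}, and using \eqref{square}, we get
\[
H_\nu\geq d\Gamma_\nu(he^{-2\tau h})-4\re\int b_\nu^*\,\psi_\dn\psi_\up(x,\tau)\,dx+2(h^{-1}e^{-2\tau h})(0,0)\int|b_\nu|^2 .
\]
We use this for $(1-\delta)H_\nu$ in \eqref{decomp}. For the remainder we use $\delta H_\nu\geq\delta\,d\Gamma_\nu(c|k|^{1/2}-1)$, and we drop the second term of \eqref{decomp}.

At fixed $\tau$ the operators $\psi_\sigma$ are uniformly bounded. We may thus replace $b_\nu$ and $b$ by $M$, with an error $o(L^3)$ in $\cF(\omega)$. The resulting Hamiltonian is quadratic, with dispersion and gap function
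\[
\xi'=(1-\delta)he^{-2\tau h}+\delta(c|k|^{1/2}-1)-\mu-1\,,\qquad\Delta'=(1-\delta)\Delta e^{-2\tau h}.
\]
With $E'=\sqrt{\xi'^2+\Delta'^2}$, and with $h=k^2+1$ and $\alpha=(1-1/a)/(2\pi)$ in the limit, we obtain
\begin{align*}
\liminf\frac{\cF(\omega)}{L^3}\geq\frac{\alpha\Delta^2}4+\int\Big[&\xi'-E'+(1-\delta)\frac{\Delta^2e^{-2\tau h}}{2h}\\
&-2T\ln\big(1+e^{-E'/T}\big)\Big]\frac{dk}{(2\pi)^3}\,.
\end{align*}

For $|k|$ large, depending on $\delta$ but not on $\tau$, we have $\xi'\geq(1-\delta)he^{-2\tau h}$. The first three terms in the bracket then have a non-negative sum, and Fatou's lemma allows us to let $\tau\to0$. After this limit their sum is at least $-C|k|^{-4}$ for large $|k|$, uniformly in small $\delta$, so we can also let $\delta\to0$. Since
\[
\int\Big(\frac1{2k^2}-\frac1{2h}\Big)\frac{dk}{(2\pi)^3}=\frac1{8\pi}\,,
\]
the lower bound becomes $\mathcal B_T(\Delta)$. Together with \eqref{upper} and $K(\omega)\lesssim1$, this gives $\mathcal B_T(\Delta)\leq\mathcal B_T(\Delta_T)$. The minimizer is unique, and therefore $\Delta=\Delta_T$.

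\end{document}
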